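\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}{Lemma}[subsection]
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\E}{\mathrm E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dist}[1]{\bigl\|\,|#1|\,\bigr\|}

\begin{document}

\begin{center}
\textbf{AN IMPROVEMENT OF SZEG\H O'S OMEGA THEOREM\\
FOR THE SPHERE AND FOR RATIONAL ELLIPSOIDS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
\textbf{Abstract.} Let $P(R)$ be the number of integer points in the three-dimensional ball of radius $R$, minus the volume of that ball. Theorems of Szeg\H o (1926) and Tsang (2000) show that $P(R)$ takes negative and positive values of size $R\sqrt{\log R}$, which is also its root mean square. We prove that it takes values of both signs of size $R\log R$, the maximal order suggested by a probabilistic model. The same holds for every rational ellipsoid. We also locate such values: on average, balls of integer radius contain too few points and balls of half-integer radius too many.
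\end{quote}

\section{Introduction}

The sphere problem concerns the size of
\[
P(R)=\#\{v\in\ZZ^3:|v|\le R\}-\frac{4\pi}{3}R^3
\]
for large $R$. It is conjectured that $P(R)\ll R^{1+\epsilon}$ for every positive $\epsilon$. Building on Chamizo and Iwaniec (1995), Heath-Brown (1999) proved $P(R)\ll R^{21/16+\epsilon}$. In the other direction,
\begin{equation}\label{old}
P(R)=\Omega_\pm\bigl(R\sqrt{\log R}\bigr).
\end{equation}
Our aim is to replace $\sqrt{\log R}$ by $\log R$ in this statement.

The negative half of \eqref{old} is due to Szeg\H o (1926). On the positive side, Adhikari and P\'etermann (1991) obtained $\Omega_+(R\log\log R)$, and Tsang (2000) completed \eqref{old}. To our knowledge, neither half has been improved since. The mean square formula of Jarn\'\i k (1940), for which see also Bleher and Dyson (1994), implies that
\begin{equation}\label{jarnik}
\frac1X\int_X^{2X}\Bigl(\frac{P(R)}R\Bigr)^2\dd R\asymp\log X
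\end{equation}
for large $X$. Thus \eqref{old} leaves open whether $P$ ever exceeds its root mean square by an unbounded factor. More is known in the plane, where Lamzouri (2026), following Soundararajan (2003), reached the conjectured maximal order. Like Szeg\H o's, their arguments make a large number of cosines point in the same direction.

Our approach has a parallel in the work of Barbe and McCormick (2008) on ruin probabilities for weighted sums of independent innovations. They show that such a sum reaches a high level in one of two ways. If the tail of the innovations is light compared with the decay of the weights, many innovations cooperate. Otherwise it is enough to push the few with the largest weights. In the first case their lower bound comes from a change of law, under which the mean of the sum is a Riemann sum and the fluctuations are of smaller order.

Both the dichotomy and the change of law have analogues here. After a regrouping of its Fourier series, $P(R)/R$ resembles a weighted sum of independent innovations with exponential tails. This puts the sphere in the second regime, whereas Szeg\H o's argument belongs to the first. We push a single innovation and compute the new mean. The proofs use no independence hypothesis and no theorem of that paper.

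Two older ideas enter. The regrouping is the one used by Heath-Brown (1992) for the divisor problem. Our change of law amounts to an average along an arithmetic progression, a device of Erd\H os and Shapiro (1951) which Adhikari and P\'etermann (1991) applied to lattice points. Here the progression is in the variable $R$ rather than $R^2$.

Section 2 states the omega theorems, and section 3 describes the radii which produce them. Section 4 gives a mean value estimate for any rational lattice. Sections 5 and 6 contain the remaining proofs.

\medskip\noindent\textbf{Notation.} We write $f=\Omega_+(g)$ if $\limsup f/g>0$, $f=\Omega_-(g)$ if $\liminf f/g<0$, and $f=\Omega_\pm(g)$ if both hold. The distance from $t$ to $\ZZ$ is $\|t\|$. We put $e(t)=e^{2\pi it}$ and $\hat g(\xi)=\int g(t)e(-t\xi)\dd t$. The number of $v\in\ZZ^3$ with $|v|^2=n$ is $r(n)$.

\section{Main results}

Let $\chi$ be the nonprincipal character modulo $4$, so that $L(2,\chi)$ is Catalan's constant. Set
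\[
F(R)=\frac{P(R)}R,\qquad \kappa=\frac{\pi}{2L(2,\chi)}=1.7149\ldots
\]
Our first theorem gives large values in every long interval.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, whenever $4\le H\le X$,
\[
\inf_{X\le R\le X+H}F(R)\le-\kappa\log H+C
\quad\text{and}\quad
\sup_{X\le R\le X+H}F(R)\ge\frac\kappa2\log H-C .
\]
In particular,
\[
\liminf_{R\to\infty}\frac{P(R)}{R\log R}\le-\kappa
\quad\text{and}\quad
\limsup_{R\to\infty}\frac{P(R)}{R\log R}\ge\frac\kappa2 .
\]
\end{theorem}

It follows that $P(R)/(R\sqrt{\log R})$ is unbounded in both directions. Moreover, for fixed $\epsilon>0$ and large $X$, values of both signs and of size $\gg_\epsilon R\log R$ occur in $[X,X+X^\epsilon]$.

We expect $R\log R$ to be the true maximal order, for a heuristic reason given in section 3. We do not prove this; a matching upper bound would imply the sphere conjecture. Nor do we claim that the constants are optimal.

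The change of law also bounds from below the frequency of large values.

\begin{theorem}\label{tail}
Let $X$ be large and let $R$ be uniformly distributed on $[X,2X]$. For some absolute constant $C$,
\begin{align*}
\Pr\{F(R)<-v\}&\gg e^{-2v/\kappa}/\log X&&\text{if }0\le v\le\kappa\log X-C,\\
\Pr\{F(R)>v\}&\gg e^{-4v/\kappa}/\log X&&\text{if }0\le v\le\tfrac\kappa2\log X-C.
\end{align*}
\end{theorem}

Our third result shows that Theorem \ref{main} is not peculiar to $\ZZ^3$. Call a lattice $\Lambda$ in $\RR^3$ \emph{rational} if $|v|^2$ is rational for every $v\in\Lambda$. With $V$ the covolume of $\Lambda$, put
\[
P_\Lambda(R)=\#\{v\in\Lambda:|v|\le R\}-\frac{4\pi}{3V}R^3 .
\]
These are the error terms for the integer points in the ellipsoids $Q(x)\le R^2$, where $Q$ is a positive definite ternary form with rational coefficients.

\begin{theorem}\label{ell}
For every rational lattice $\Lambda$ in $\RR^3$, we have $P_\Lambda(R)=\Omega_\pm(R\log R)$.
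\end{theorem}

\section{Which radii give a large error?}

We begin with a heuristic, which is not used in any proof. Poisson summation suggests that
\[
F(R)\approx-\frac1\pi\sum_{n\ge1}\frac{r(n)}n\cos(2\pi R\sqrt n)
=-\sum_{s\text{ squarefree}}Y_s(R\sqrt s),
\]
where
\[
Y_s(\theta)=\frac1\pi\sum_{m\ge1}\frac{r(sm^2)}{sm^2}\cos(2\pi m\theta).
\]
The numbers $\sqrt s$ are linearly independent over $\QQ$, so the $Y_s(R\sqrt s)$ behave like independent random variables. Since $r(sm^2)$ is roughly $m\sqrt s$, the function $Y_s$ is roughly $s^{-1/2}$ times a function with a logarithmic singularity at the origin. It therefore has an exponential tail. The corresponding functions for the circle are bounded.

Suppose that we can afford an event of probability $e^{-M}$. Aligning about $M$ cosines gives a deviation of order $\sqrt M$. Pushing $Y_1$ alone, by requiring $\|R\|\le e^{-M}$, gives a deviation of order $M$. With $M$ of order $\log R$, the first strategy yields Szeg\H o's bound and the second yields ours.

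In the same model, if we keep the indices $s\le X^{O(1)}$, the moment generating function at a small fixed argument is $X^{O(1)}$. Chernoff's bound then says that the largest of $X^{O(1)}$ samples is $O(\log X)$. This is why we expect Theorem \ref{main} to give the right order.

\medskip

We now state what can be proved about this scenario. Let
\[
f_K(\theta)=\frac1\pi\sum_{1\le m\le K}\frac{r(m^2)}{m^2}\cos(2\pi m\theta)
\]
be the truncation of $Y_1$. Define a multiplicative function $\nu$ by setting, for $j\ge1$,
\[
\nu(p^j)=\begin{cases}
-2^{1-2j}&\text{if }p=2,\\
0&\text{if }p\equiv1\pmod4,\\
2p^{2-2j}/(p^2+1)&\text{if }p\equiv3\pmod4 .
\end{cases}
\]

\begin{theorem}\label{mean}
Uniformly in integers $X\ge4$ and in $\theta\in[0,1]$,
\[
\frac1X\sum_{X<k\le2X}F(k+\theta)=-f_X(\theta)+O\bigl(\sqrt{\log X}\bigr).
\]
If $\theta=a/q$ in lowest terms, this equals $-\kappa\nu(q)\log X+O_q(\sqrt{\log X})$.
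\end{theorem}

Since $\nu(1)=1$ and $\nu(2)=-1/2$, the mean of $F$ is asymptotic to $-\kappa\log X$ over integer radii and to $(\kappa/2)\log X$ over half-integer radii.

After a slight smoothing, the shifted mean is also the typical value. Fix a smooth even probability density $\phi$ supported in $[-1,1]$. For $K\ge1$ and $R\ge2$, put
\begin{equation}\label{FK}
F_K(R)=\int F(R+u/K)\,\phi(u)\dd u .
\end{equation}

\begin{theorem}\label{var}
Fix $0<\alpha<1/2$ and let $K=X^\alpha$. Uniformly in large integers $X$ and in $\theta\in[0,1]$,
\[
\frac1X\sum_{X<k\le2X}\bigl(F_K(k+\theta)+f_K(\theta)\bigr)^2\ll_\alpha\log X .
\]
\end{theorem}

Combine this with Chebyshev's inequality and Lemma \ref{hurwitz} below. For fixed $\epsilon>0$, all but $O_{\alpha,\epsilon}(X/\log X)$ of the integers in $(X,2X]$ lie within $X^{-\alpha}$ of a radius at which $F\le-(\alpha\kappa-\epsilon)\log X$. The same holds for half-integers, with $F\ge(\alpha\kappa/2-\epsilon)\log X$.

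\section{Generalities}

In this section $\Lambda$ is a rational lattice, $\Lambda^*$ is its dual, and implied constants may depend on $\Lambda$ and $\phi$. We write $F(R)=P_\Lambda(R)/R$ and define $F_K$ by \eqref{FK}. We also put
\[
\rho(m)=\#\{w\in\Lambda^*:|w|=m\},\qquad
f_K(\theta)=\frac1{\pi V}\sum_{1\le m\le K}\frac{\rho(m)}{m^2}\cos(2\pi m\theta).
\]
For $\Lambda=\ZZ^3$ this is the notation of the previous sections.

The next proposition says that a random integer shift of the radius leaves only the contribution of the dual vectors of integer length.

\begin{proposition}\label{master}
Let $A\ge2$ and $1\le K\le A$ be real numbers. Let $U_1$ and $U_2$ be independent and uniform on $\{0,\dots,M-1\}$, where $M$ is a positive integer. Then
\begin{align}
\E F_K(A+U_1)&=-f_K(A)+O\Bigl(1+\frac{K\log 2K}M\Bigr),\label{one}\\
\E F_K(A+U_1+U_2)&=-f_K(A)+O\Bigl(1+\frac{K^2}{M^2}\Bigr).\label{two}
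\end{align}
\end{proposition}

The proof rests on two lemmas. The Gram matrices of $\Lambda$ and $\Lambda^*$ are rational, so there is a positive integer $D$ such that $D|v|^2\in\ZZ$ for all $v$ in either lattice. If $m$ is the integer nearest to $|v|$ and $|v|\ne m$, then $\bigl||v|^2-m^2\bigr|\ge1/D$. Hence, for $v$ in either lattice and $Y\ge1$,
\begin{equation}\label{gap}
|v|\le Y\ \text{ and }\ |v|\notin\ZZ
\quad\Longrightarrow\quad\dist v\ge\frac1{3DY}.
\end{equation}
Set $\Psi(t)=2\hat\phi\bigl(t/(16D)\bigr)^2$. This is an even nonnegative Schwartz function which is at least $1$ on $[-2,2]$. Its Fourier transform is supported in $[-1/(8D),1/(8D)]$.

Our first lemma counts the dual vectors whose length is nearly an integer. It uses the radial form of Poisson's formula, as in Guinand (1959).

\begin{lemma}\label{shell}
For $Y\ge1$ and $0\le\delta\le1/2$,
\[
\#\bigl\{w\in\Lambda^*:|w|\le Y,\ \dist w\le\delta\bigr\}\ll\delta Y^3+Y^2 .
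\]
In particular, $\sum_{m\le Y}\rho(m)\ll Y^2$.
\end{lemma}

\begin{proof}
If $g$ is an even Schwartz function on $\RR$, then $x\mapsto g(|x|)$ is a Schwartz function on $\RR^3$. Its Fourier transform at a vector of length $\xi>0$ is
\[
\frac2\xi\int_0^\infty tg(t)\sin(2\pi t\xi)\dd t=-\frac{\hat g'(\xi)}{2\pi\xi}.
\]
Take $g(t)=\Psi(t/Y)\cos(2\pi mt)$, with $m$ an integer in $[1,Y]$. For $\xi\ge0$ we have $\hat g(\xi)=\frac Y2\hat\Psi(Y(\xi-m))$, which is supported where $|\xi-m|\le1/(8DY)$. By \eqref{gap} with $2Y$ in place of $Y$, a vector of $\Lambda$ whose length is in this range has length exactly $m$. Moreover $\hat g'(m)=0$, because $\hat\Psi$ is even. The three-dimensional transform therefore vanishes on $\Lambda$, and Poisson's formula gives
\[
\sum_{w\in\Lambda^*}\Psi(|w|/Y)\cos(2\pi m|w|)=0\qquad(1\le m\le Y).
\]
For $m=0$ the same sum is $O(Y^3)$.

Let $J$ be the integer part of $\min(Y,1/(2\delta))$. The Fej\'er kernel $\sum_{|m|<J}(1-|m|/J)\cos(2\pi mt)$ is nonnegative, and it is at least $4J/\pi^2$ when $\|t\|\le1/(2J)$. Evaluate it at $t=|w|$ and sum against $\Psi(|w|/Y)$. This bounds the required count by $O(Y^3/J)$.
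\end{proof}

Our second lemma separates the two kinds of dual vectors in the classical expansion of the error term.

\begin{lemma}\label{expansion}
For $R\ge2$ and $1\le K\le R$,
\[
F_K(R)=-f_K(R)-\frac1{\pi V}\sum_{\substack{w\in\Lambda^*\\|w|\notin\ZZ}}
\frac{\hat\phi(|w|/K)}{|w|^2}\cos(2\pi R|w|)+O(1).
\]
\end{lemma}

\begin{proof}
Let $h(y)=K\phi(K(y-R))/y$, so that $F_K(R)=\int P_\Lambda(y)h(y)\dd y$. The function $x\mapsto\int_{|x|}^\infty h(y)\dd y$ is smooth and compactly supported on $\RR^3$. The ball of radius $y$ has Fourier transform
\[
-\frac{y\cos(2\pi y|w|)}{\pi|w|^2}+\frac{\sin(2\pi y|w|)}{2\pi^2|w|^3}
\]
at $w\ne0$. In Poisson's formula the term $w=0$ cancels the volume, and we obtain
\[
VF_K(R)=-\sum_{w\ne0}\frac{\hat\phi(|w|/K)}{\pi|w|^2}\cos(2\pi R|w|)
+\sum_{w\ne0}\frac1{2\pi^2|w|^3}\int h(y)\sin(2\pi y|w|)\dd y .
\]
Since $\int|h|\ll1/R$ and $\int|h'|\ll K/R$, the last integral is $\ll R^{-1}\min(1,K/|w|)$. The second sum is thus $\ll R^{-1}\log2K\ll1$.

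In the first sum, consider the vectors of integer length $m$. Replacing $\hat\phi(m/K)$ by the indicator of $m\le K$ costs
\[
\ll\sum_{m\ge1}\frac{\rho(m)}{m^2}\min\Bigl(\frac mK,\frac Km\Bigr)\ll1
\]
by Lemma \ref{shell}. After this replacement they contribute $-Vf_K(R)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{master}]
The function $f_K$ has period $1$, and $|\E e(tU_1)|\le1/(2M\|t\|)$. Take $s=1$ for \eqref{one} and $s=2$ for \eqref{two}. By Lemma \ref{expansion}, the error is
\begin{equation}\label{err}
\ll1+\frac1{M^s}\sum_{|w|\notin\ZZ}\frac{|\hat\phi(|w|/K)|}{|w|^2\,\dist w^s}.
\end{equation}
Split the vectors with $|w|\le Y$ according to the dyadic size $\delta$ of $\dist w$. By \eqref{gap}, only $\delta\gg1/Y$ occurs, and by Lemma \ref{shell} each class has $O(\delta Y^3)$ elements. Consequently,
\[
\sum_{\substack{|w|\le Y\\|w|\notin\ZZ}}\dist w^{-s}\ll
\begin{cases}Y^3\log2Y&\text{if }s=1,\\Y^4&\text{if }s=2.\end{cases}
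\]
Now split the sum in \eqref{err} dyadically in $|w|$ and use $\hat\phi(\xi)\ll(1+|\xi|)^{-3}$. The sum is $O(K\log2K)$ when $s=1$ and $O(K^2)$ when $s=2$.
\end{proof}

\section{Proof of the results of section 2}

\subsection{Preliminaries}

We first record the change of law, for an arbitrary rational lattice.

\begin{sublemma}\label{tilt}
Let $4\le H\le X$, $1\le K\le H$ and $\theta\in\RR$. There is a probability measure $\mu$ on $[X,X+H]$, with Lebesgue density $O(K/H)$, such that
\[
\int F\dd\mu=-f_K(\theta)+O(1).
\]
\end{sublemma}

\begin{proof}
Let $M=\lfloor H/4\rfloor$, and choose $A\in[X+1,X+2)$ congruent to $\theta$ modulo $1$. Let $Z$ have density $\phi$ and be independent of $U_1$ and $U_2$. Take for $\mu$ the law of $A+U_1+U_2+Z/K$. It is supported in $[X,X+2M+1]\subset[X,X+H]$. The atoms of $U_1+U_2$ have mass at most $1/M$, so $\mu$ has density $O(K/M)$. Since $M\ge H/8$, the result follows from \eqref{two}.
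\end{proof}

Next we evaluate the shifted mean for the sphere.

\begin{sublemma}\label{hurwitz}
Let $\Lambda=\ZZ^3$ and let $a/q$ be in lowest terms. For $K\ge1$,
\[
f_K(a/q)=\kappa\nu(q)\log K+O_q(1).
\]
\end{sublemma}

\begin{proof}
We use a formula of Hurwitz; see Olds (1941) for a proof. It states that $r(m^2)/6$ is multiplicative in $m$, equals $1$ when $m$ is a power of $2$, and equals $\sigma(p^j)-\chi(p)\sigma(p^{j-1})$ when $m=p^j$ with $p$ odd. Here $\sigma$ is the sum of divisors. Equivalently,
\[
\frac{r(m^2)}{6m}=\sum_{d\mid m}\eta(d),
\]
where $\eta$ is multiplicative and, for $j\ge1$,
\[
\eta(2^j)=-2^{-j},\qquad\eta(p^j)=(1-\chi(p))p^{-j}\quad(p\text{ odd}).
\]
Therefore
\[
f_K(a/q)=\frac6\pi\sum_{d\le K}\frac{\eta(d)}d\sum_{l\le K/d}\frac{\cos(2\pi dla/q)}l .
\]
The inner sum is $\log(K/d)+O(1)$ if $q\mid d$, and $O_q(1)$ otherwise. Since $\eta(d)\ll d^{-1/2}$, the series $\sum|\eta(d)|d^{-1}\log2d$ converges, and
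\[
f_K(a/q)=\frac6\pi\Bigl(\sum_{q\mid d}\frac{\eta(d)}d\Bigr)\log K+O_q(1).
\]
The Euler factor $\sum_{i\ge0}\eta(p^i)p^{-i}$ equals $2/3$ for $p=2$ and $(1-\chi(p)p^{-2})/(1-p^{-2})$ for odd $p$. Hence
\[
\frac6\pi\sum_{d\ge1}\frac{\eta(d)}d=\frac6\pi\cdot\frac{\zeta(2)}{2L(2,\chi)}=\kappa .
\]
Summing a geometric series shows that restricting the Euler factor at $p$ to $i\ge j$ multiplies it by $\nu(p^j)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Apply Lemma \ref{tilt} with $K=H$. By Lemma \ref{hurwitz}, the mean of $F$ under $\mu$ is $-\kappa\log H+O(1)$ for $\theta=0$, and $(\kappa/2)\log H+O(1)$ for $\theta=1/2$. Each mean lies between the infimum and the supremum of $F$ on $[X,X+H]$. The choice $H=X$ gives the last assertion.\qed

\subsection{Proof of Theorem \ref{tail}}

Apply Lemma \ref{tilt} with $H=X$ and $\theta=0$. There is an absolute constant $C_0>0$ such that $\int F\dd\mu\le-\kappa\log K+C_0$ for $1\le K\le X$. Take $C=C_0+1$ and $K=e^{(v+C)/\kappa}$, which lies in this range. Then $\int F\dd\mu\le-v-1$. The set where $F\ge-v$ contributes at least $-v$ to the integral, so
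\[
1\le\int_{\{F<-v\}}|F|\dd\mu
\ll K\,\E\bigl(|F(R)|\,\mathbf 1\{F(R)<-v\}\bigr)
\ll K\bigl(\log X\cdot\Pr\{F(R)<-v\}\bigr)^{1/2}.
\]
The last step uses the Cauchy--Schwarz inequality and \eqref{jarnik}. This proves the first bound. The second follows in the same way, with $-F$ in place of $F$, $\theta=1/2$ and $K=e^{2(v+C)/\kappa}$.\qed

\subsection{Proof of Theorem \ref{ell}}

Dilating $\Lambda$ by the square root of a positive rational changes neither the hypothesis nor the conclusion. We may thus assume that $\Lambda^*$ contains a vector $w_0$ of length $1$. Complete it to an orthogonal family $w_0,w_1,w_2$ of nonzero vectors of $\Lambda^*$, which is possible by rationality. Then
\[
|xw_0+yw_1+zw_2|^2=x^2+ay^2+bz^2
\]
with $a$ and $b$ positive rationals. Two lemmas replace Hurwitz's formula.

\begin{sublemma}\label{many}
For large $K$ we have $f_K(0)\gg\log K$.
\end{sublemma}

\begin{proof}
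By partial summation it suffices to show that $\sum_{m\le Y}\rho(m)\gg Y^2$ for large $Y$. Let $\mathcal O$ be the ring of integers of the imaginary quadratic field $\mathbb K=\QQ(\sqrt{-b/a})$. For nonzero $\beta,\gamma\in\mathcal O$, define rationals $m,x,y,z$ by
\[
m+x=|\beta|^2,\qquad m-x=a|\gamma|^2,\qquad y+z\sqrt{-b/a}=\beta\bar\gamma .
\]
Then $x^2+ay^2+bz^2=m^2$. These four numbers have a common denominator $D_1$ depending only on $\Lambda$. So $w=D_1(xw_0+yw_1+zw_2)$ lies in $\Lambda^*$ and has integer length $D_1m$. This length is $O(T^2)$ if $|\beta|,|\gamma|\le T$.

The vector $w$ determines $|\beta|^2$ and $\beta\bar\gamma$, hence $\gamma/\beta$. Two coprime pairs with the same ratio differ by a unit, so each $w$ arises from at most six coprime pairs.

It remains to count coprime pairs. An ideal of norm $n\le T^2$ has $cT^2/n+O(T/\sqrt n)$ nonzero elements of modulus at most $T$, where $c>0$ depends only on $\mathbb K$. The estimate is uniform because there are finitely many ideal classes. An ideal of larger norm has no such element. By M\"obius inversion, the number of coprime pairs with $0<|\beta|,|\gamma|\le T$ is $c^2T^4/\zeta_{\mathbb K}(2)+O(T^3)$. We obtain $\gg T^4$ vectors of integer length $O(T^2)$, as required.
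\end{proof}

The opposite sign comes from a prime at which the form is anisotropic.

\begin{sublemma}\label{aniso}
There is an integer $q\ge2$, depending only on $\Lambda$, such that for every $K\ge1$,
\[
\min_{1\le j<q}f_K(j/q)\le-\frac{f_K(0)}{2q}.
\]
\end{sublemma}

\begin{proof}
The Hilbert symbol $(-a,-b)$ equals $-1$ at the real place. Its product over all places is $1$ (Serre, 1973, chapter III, Theorem 3), so it equals $-1$ at some prime $p$. This means that $x^2+ay^2+bz^2$ has no nontrivial zero over $\QQ_p$. The primitive vectors of $\Lambda^*\otimes\ZZ_p$ form a compact set on which the form does not vanish. Hence there is an integer $t\ge0$ such that $|w|^2$ has $p$-adic valuation at most $2t$ for all $w\in\Lambda^*\setminus p\Lambda^*$.

Put $q=p^{2t+1}$. A vector of $\Lambda^*$ whose length is a multiple of $q$ must then lie in $p^{t+1}\Lambda^*$. Thus $\rho(ql)=\rho(p^tl)$ for all $l\ge1$, and
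\[
\sum_{0\le j<q}f_K(j/q)=\frac q{\pi V}\sum_{l\le K/q}\frac{\rho(ql)}{(ql)^2}
=\frac{p^{2t}}q\cdot\frac1{\pi V}\sum_{l\le K/q}\frac{\rho(p^tl)}{(p^tl)^2}
\le\frac{f_K(0)}2 .
\]
Subtracting the term $j=0$ gives the result.
\end{proof}

Now apply Lemma \ref{tilt} with $K=H=X$. With $\theta=0$, Lemma \ref{many} gives a radius in $[X,2X]$ at which $-F\gg\log X$. With the fraction $\theta=j/q$ from Lemma \ref{aniso}, we get one at which $F\gg\log X$. This proves Theorem \ref{ell}.\qed

\section{Proof of the results of section 3}

From now on $\Lambda=\ZZ^3$, and we take $D=1$.

\subsection{Proof of Theorem \ref{mean}}

The number of lattice points in the ball is nondecreasing in $R$ and is $O(R^3)$. Hence $F(R+u)\ge F(R)-O(Ru)$ for $R\ge1$ and $0\le u\le2$. For $R\ge4$ and $K\ge1$ it follows that
\[
F_K(R-1/K)-O(R/K)\le F(R)\le F_K(R+1/K)+O(R/K).
\]
By Lemma \ref{shell}, for $1\le K\le X$,
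\[
f_K(\theta\pm1/K)-f_K(\theta)\ll\frac1K\sum_{m\le K}\frac{\rho(m)}m\ll1,
\qquad f_X(\theta)-f_K(\theta)\ll\log\frac{2X}K .
\]
Apply \eqref{one} with $M=X$ and $A=X+1+\theta\pm1/K$. This gives
\[
\frac1X\sum_{X<k\le2X}F(k+\theta)=-f_X(\theta)+O\Bigl(\frac XK+\frac{K\log X}X\Bigr).
\]
The choice $K=X/\sqrt{\log X}$ proves the first assertion, and Lemma \ref{hurwitz} gives the second.\qed

\subsection{Proof of Theorem \ref{var}}

We need to know that square roots of nonsquares are rarely close to each other modulo $1$.

\begin{sublemma}\label{pairs}
Let $1\le B\le A<X/2$ and $\epsilon>0$. The number of pairs of positive nonsquares $n'<n$ with
\[
\sqrt n\le A,\qquad\sqrt{n'}\le B,\qquad\|\sqrt n-\sqrt{n'}\|\le1/X
\]
is $O_\epsilon(A^3BX^{\epsilon-1})$.
\end{sublemma}

\begin{proof}
Let $j$ be the integer nearest to $\sqrt n-\sqrt{n'}$. This difference is at least $1/(2A)>1/X$, so $1\le j\le A$. Squaring $\sqrt n=\sqrt{n'}+j+O(1/X)$ shows that the integer $l=n-n'-j^2$ satisfies
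\[
l=2j\sqrt{n'}+O(A/X).
\]
Thus $l\ll jB$, and the integer $h=l^2-4j^2n'$ is $O(jAB/X)$. It is nonzero because $n'$ is not a square. The triple $(j,h,l)$ determines the pair.

For given $j$ and $h$, the congruence $l^2\equiv h\pmod{4j^2}$ has $O(X^{\epsilon/2}\gcd(h,4j^2))$ solutions modulo $4j^2$. Each accounts for $O(1+B/j)$ values of $l$. Finally, for any $T>0$,
\[
\sum_{0<|h|\le T}\gcd(h,4j^2)\le2T\sum_{d\mid4j^2}1\ll TX^{\epsilon/2}.
\]
The number of pairs is therefore
\[
\ll X^\epsilon\sum_{j\le A}\Bigl(1+\frac Bj\Bigr)\frac{jAB}X\ll A^3BX^{\epsilon-1}.\qedhere
\]
\end{proof}

To prove the theorem, fix $\beta$ with $\alpha<\beta<1/2$ and let $Y=X^\beta$. Since $\hat\phi$ decays faster than any power, the terms with $|w|>Y$ in Lemma \ref{expansion} contribute $O(1)$. Hence
\[
F_K(k+\theta)+f_K(\theta)=\operatorname{Re}\sum_{\substack{n\le Y^2\\n\text{ nonsquare}}}c_ne(k\sqrt n)+O(1),
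\]
where $c_n$ does not depend on $k$ and $|c_n|\le r(n)/n$.

Majorize the indicator of $X<k\le2X$ by $\Psi(k/X)$. By Poisson's formula, $\sum_k\Psi(k/X)e(kt)$ is $O(X)$ and vanishes unless $\|t\|\le1/X$. The mean square in the theorem is therefore
\[
\ll1+\sum_{n\le Y^2}\frac{r(n)^2}{n^2}
+\sum_{\substack{n'<n\le Y^2\text{ nonsquares}\\\|\sqrt n-\sqrt{n'}\|\le1/X}}\frac{r(n)r(n')}{nn'} .
\]
Choi, Kumchev and Osburn (2005) give an asymptotic formula for $\sum_{n\le N}r(n)^2$, of which we only need that the sum is $O(N^2)$. It makes the first sum $O(\log X)$.

In the second sum, use the elementary bound $r(n)\ll n^{1/2+\epsilon}$, and split into dyadic ranges $\sqrt n\asymp A$ and $\sqrt{n'}\asymp B$. By Lemma \ref{pairs}, each of the $O(\log^2X)$ ranges contributes
\[
\ll\frac{X^{2\epsilon}}{AB}\,A^3BX^{\epsilon-1}\ll X^{2\beta-1+3\epsilon}.
\]
For $\epsilon$ small enough the total is $O(1)$, which completes the proof.\qed

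\section*{References}
{\small\setlength{\parindent}{-1em}\setlength{\leftskip}{1em}\setlength{\parskip}{2pt}
\noindent\hspace*{-1em}S.D. Adhikari, Y.-F.S. P\'etermann (1991). Lattice points in ellipsoids, \textsl{Acta Arith.}, 59, 329--338.

Ph. Barbe, W.P. McCormick (2008). An extension of a logarithmic form of Cram\'er's ruin theorem to some FARIMA and related processes, arXiv preprint.

P.M. Bleher, F.J. Dyson (1994). Mean square limit for lattice points in a sphere, \textsl{Acta Arith.}, 68, 383--393.

F. Chamizo, H. Iwaniec (1995). On the sphere problem, \textsl{Rev. Mat. Iberoamericana}, 11, 417--429.

S.K.K. Choi, A.V. Kumchev, R. Osburn (2005). On sums of three squares, \textsl{Int. J. Number Theory}, 1, 161--173.

P. Erd\H os, H.N. Shapiro (1951). On the changes of sign of a certain error function, \textsl{Canad. J. Math.}, 3, 375--385.

A.P. Guinand (1959). Concordance and the harmonic analysis of sequences, \textsl{Acta Math.}, 101, 235--271.

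D.R. Heath-Brown (1992). The distribution and moments of the error term in the Dirichlet divisor problem, \textsl{Acta Arith.}, 60, 389--415.

D.R. Heath-Brown (1999). Lattice points in the sphere, in \textsl{Number Theory in Progress}, vol.~2, de Gruyter, 883--892.

V. Jarn\'\i k (1940). \"Uber die Mittelwerts\"atze der Gitterpunktlehre V, \textsl{\v Casopis P\v est. Mat. Fys.}, 69, 148--174.

Y. Lamzouri (2026). Sharp omega results for the divisor and circle problems, preprint (\texttt{arXiv:2605.21476}).

C.D. Olds (1941). On the representations, $N_3(n^2)$, \textsl{Bull. Amer. Math. Soc.}, 47, 499--503.

J.-P. Serre (1973). \textsl{A Course in Arithmetic}, Springer.

K. Soundararajan (2003). Omega results for the divisor and circle problems, \textsl{Int. Math. Res. Not.}, no.~36, 1987--1998.

G. Szeg\H o (1926). Beitr\"age zur Theorie der Laguerreschen Polynome II: Zahlentheoretische Anwendungen, \textsl{Math. Z.}, 25, 388--404.

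K.-M. Tsang (2000). Counting lattice points in the sphere, \textsl{Bull. London Math. Soc.}, 32, 679--688.
\par}

\end{document}
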